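# A short proof of the indistinguishability of percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyons and Schramm proved that the infinite clusters of an invariant insertion-tolerant percolation on a unimodular transitive graph are indistinguishable. We give a short proof of the full theorem. It walks around the minimal spanning forest of the configuration, and uses no random walk, ergodic theory, or information about the number, ends or transience of the clusters. In a separate final section, the same method shows that heavy clusters are indistinguishable without unimodularity, answering a question of Lyons and Schramm.

## 1. Introduction

Let $G=(V,E)$ be a connected, locally finite graph, and let $\Gamma$ be a closed subgroup of $\mathrm{Aut}(G)$. A *percolation* is a random set $\omega\subset E$. We write $C_\omega(v)$ for the cluster of $v$, and $\omega\cup e$ for $\omega\cup\{e\}$.

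The percolation is *insertion tolerant* if, for every edge $e$ and every event $B$ of positive probability, the event $\{\xi\cup e:\xi\in B\}$ has positive probability.

Fix a measurable set $\mathcal A\subset 2^V\times2^E$ that is invariant under the diagonal action of $\Gamma$. The *type* of a vertex $v$, and of its cluster, is
$$f(v,\omega)=\mathbf 1_{\mathcal A}\big(C_\omega(v),\omega\big).$$
It may depend on the whole configuration.

**Theorem 1** (Lyons–Schramm [LS, Theorem 3.3]). *Suppose that $\Gamma$ is transitive and unimodular, and that $\omega$ is $\Gamma$-invariant and insertion tolerant. Then almost surely all infinite clusters of $\omega$ have the same type.*

### Previous work

Häggström and Peres [HP] obtained a partial result, for increasing properties of Bernoulli clusters. The proof of Theorem 1 in [LS] has five parts.

1. Ergodic components are insertion tolerant, so the number of infinite clusters is $0$, $1$ or $\infty$.
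2. In the last case every infinite cluster has infinitely many ends.
3. Such clusters are transient. This uses invariant subforests with $p_c<1$ from [BLPS], Lyons's theorem on percolation and random walks on trees, and Rayleigh monotonicity.
4. Two-sided delayed random walk is stationary.
5. If the theorem fails, there are pivotal edges. The walk finds them far from the origin, contradicting measurability.

See [H] for an exposition and [AL, Theorem 6.15] for the extension to unimodular random networks.

The closest alternative proof I know is due to El Alami, Pete and Timár [EPT]. They show that, on Cayley graphs, moving an infinite branch between clusters preserves the type, and they note that this reproves the Lyons–Schramm theorem. Their method also covers recurrent clusters. It couples stationary walks along sets of times of positive upper density and distinguishes cases by the number of ends. The papers [HN, T2, BK] prove indistinguishability for forest models, which are not insertion tolerant.

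Without unimodularity, Theorem 1 is false. Lyons and Schramm asked whether it remains true for *heavy* clusters [LS, Question 3.17]. Tang [Ta] proved this for Bernoulli percolation and left the insertion-tolerant case open. I know of no later solution.

### What is new

We replace the random walk by the tour around the minimal spanning forest of $\omega$. The tour is generated by a permutation, so mass transport makes it stationary. It escapes to infinity in every infinite cluster, and inserting an edge changes its rule at no more than four vertices. These last two facts are deterministic and take a few lines each.

Parts 1–3 above therefore disappear, as do the case analysis and the coupling of random walks. Parts 4 and 5 become one mass transport and one use of Fatou's lemma.

**Section 2 is the whole proof of Theorem 1.** Section 3 checks the variants stated in [LS]. Section 4, which is not needed for Theorem 1, answers Question 3.17 of [LS] affirmatively.

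Several ingredients are borrowed. Comparing the type with a local approximation along a stationary sequence goes back to [LS], and is made into a general criterion in [EPT, Lemma 2.1]. Lemma 2 collects standard facts about minimal spanning forests; see [LPS]. Traversing an invariant tree to get a measure-preserving bijection is familiar from point processes [FLT, HoP]. The contribution here is the observation that this bijection survives the insertion of an edge, and so can replace the transient random walk.

## 2. Proof of Theorem 1

The hypotheses enter through two standard facts.

**Mass transport** [BLPS]. If $\varphi:V\times V\to[0,\infty]$ is invariant under the diagonal action of $\Gamma$, then $\sum_y\varphi(x,y)=\sum_y\varphi(y,x)$ for every $x$. So in an invariant random transport, the expected mass a vertex sends equals the expected mass it receives.

**Absolute continuity.** The law of $\omega\cup e$ is absolutely continuous with respect to the law of $\omega$. Indeed, let $N$ be a null event and let $B=\{\xi:\xi\cup e\in N\}$. Inserting $e$ maps $B$ into $N$, so $B$ is null by insertion tolerance.

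### 2.1. A walk to infinity that survives an insertion

This subsection is deterministic. Give the edges distinct real *costs* $U(h)$. For $K\subset V$, let $\partial K$ be the set of edges with exactly one endpoint in $K$. The (wired) minimal spanning forest of $\omega$ is
$$F(\omega)=\{h:\ h\text{ is the cheapest edge of }\omega\cap\partial K\text{ for some finite }K\subset V\}.$$
We call such a set $K$ a *witness* for $h$.

**Lemma 2.**

(a) *$F(\omega)$ has no cycles.*

(b) *Every component of $F(\omega)$ inside an infinite cluster of $\omega$ is infinite.*

(c) *$F(\omega)$ and $F(\omega\cup e)$ differ in at most two edges.*

*Proof.* (a) A cycle of $\omega$ that meets $\partial K$ does so at least twice. Hence its most expensive edge has no witness.

(b) Suppose $K$ is a finite component inside an infinite cluster. Then $\omega\cap\partial K$ is nonempty, and its cheapest edge is an edge of $F(\omega)$ leaving $K$, a contradiction.

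(c) Clearly $F(\omega\cup e)\subset F(\omega)\cup e$. Suppose that two edges $h,h'$ lie in $F(\omega)\setminus F(\omega\cup e)$, with $U(h)<U(h')$. Let $K,K'$ be their witnesses in $\omega$. Then $e$ lies in both $\partial K$ and $\partial K'$, while $h\notin\partial K'$. So
$$\partial(K\triangle K')=\partial K\,\triangle\,\partial K'$$
contains $h$, does not contain $e$, and contains no edge of $\omega$ cheaper than $h$. Thus $h\in F(\omega\cup e)$, a contradiction. ∎

A *dart* of a locally finite forest $F$ is an oriented edge $(u,v)$ of $F$; its *tail* is $u$. Order the edges of $F$ at each vertex cyclically by cost, and put
$$T(u,v)=(v,w),\qquad\text{where $vw$ is the edge that follows $vu$ at $v$.}$$
If $v$ is a leaf, then $w=u$. The map $T$ is a permutation of the darts.

Let $X_n(b)$ be the tail of $T^nb$. We call the walk $(X_n(b))_{n\ge0}$ the *tour* from $b$. It *escapes* if it visits each vertex only finitely often.

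**Lemma 3.** *Let $C$ be an infinite cluster of $\omega$, and let $e$ be any edge. There is a dart $b$ in $C$, belonging to both $F(\omega)$ and $F(\omega\cup e)$, whose tours in these two forests coincide and escape.*

*Proof.* By Lemma 2(b), we can choose a dart $a$ in an infinite component of $F(\omega)$ inside $C$.

Suppose the tour from $a$ does not escape. Then some dart repeats. Since $T$ is a permutation, the orbit $O$ of $a$ is a finite closed walk. A closed walk in a forest crosses each of its edges in both directions. So if $(v,u)\in O$, then $(u,v)\in O$, and hence $(v,w)\in O$, where $vw$ follows $vu$ at $v$. Iterating, $O$ contains every dart leaving every vertex it visits. It therefore covers the whole infinite component, a contradiction.

So the tour from $a$ escapes. By Lemma 2(c), outside a set $W$ of at most four vertices, each vertex has the same incident edges in both forests. Take $b=T^ka$, with $k$ so large that $X_n(a)\notin W$ for all $n\ge k$. ∎

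### 2.2. Inserting an edge does not change the type

**Proposition 4.** *Fix an edge $e$ and put $\omega'=\omega\cup e$. Almost surely, $f(v,\omega)=f(v,\omega')$ for every $v$ in an infinite cluster of $\omega$.*

*Proof.* Let the costs $U$ be i.i.d. uniform on $[0,1]$ and independent of $\omega$. We use the same costs for $\omega$ and $\omega'$.

Let $f_r(v,\cdot)$ be the conditional expectation of $f(v,\cdot)$ given the configuration in the ball of radius $r$ about $v$ in $G$. Set it to $0$ on patterns of probability zero. Call $v$ *$r$-bad in $\omega$* if
$$|f(v,\omega)-f_r(v,\omega)|\ge\tfrac12.$$
The probability $\varepsilon_r$ of this event does not depend on $v$. By martingale convergence, $\varepsilon_r\to0$.

Fix an oriented edge $b$ of $G$, with tail $x$. Let $M_{r,n}$ be the set of pairs $(\omega,U)$ for which $b$ is a dart of $F(\omega)$ and $X_n(b)$ is $r$-bad in $\omega$.

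For each dart $a$ of $F(\omega)$, send unit mass from the tail of $a$ to $X_n(a)$, provided that $X_n(a)$ is $r$-bad. Since $T^n$ is a permutation, an $r$-bad vertex receives mass equal to its degree in the forest. This is at most the degree $d$ of $G$. Other vertices receive nothing. Mass transport gives
$$\mathbb P\big[(\omega,U)\in M_{r,n}\big]\le d\,\varepsilon_r\qquad\text{for all }n.\tag{1}$$
The law of $(\omega',U)$ is absolutely continuous with respect to that of $(\omega,U)$. By the $\varepsilon$–$\delta$ form of absolute continuity, (1) implies
$$\delta_r:=\sup_n\,\mathbb P\big[(\omega',U)\in M_{r,n}\big]\longrightarrow0\qquad(r\to\infty).\tag{2}$$

Let $D_b$ be the event that $b$ is a dart of both forests, its two tours coincide and escape, and $f(x,\omega)\ne f(x,\omega')$.

Fix $r$. On $D_b$, for all large $n$, the ball of radius $r$ about $z=X_n(b)$ does not contain $e$. Hence $f_r(z,\omega)=f_r(z,\omega')$. But $z$ is in the cluster of $x$ in both configurations, so one of $f(z,\omega)$ and $f(z,\omega')$ is $0$ and the other is $1$. Therefore $z$ is $r$-bad in $\omega$ or in $\omega'$. Fatou's lemma, (1) and (2) give
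$$\mathbb P[D_b]\le d\,\varepsilon_r+\delta_r.$$
Letting $r\to\infty$, we get $\mathbb P[D_b]=0$.

If the insertion changes the type of a vertex in an infinite cluster of $\omega$, then it changes the type of every vertex in that cluster. By Lemma 3, one of the countably many null events $D_b$ then occurs. ∎

### 2.3. Conclusion

Call a configuration *stable* if no insertion of one edge changes the type of a vertex in one of its infinite clusters. By Proposition 4, $\omega$ is almost surely stable. By repeated use of absolute continuity, almost surely $\omega\cup H$ is stable for every finite $H\subset E$.

On this event, let $u$ and $v$ lie in infinite clusters of $\omega$. Insert the edges of a path from $u$ to $v$, one at a time. Neither vertex changes type at any step, and at the end they lie in the same cluster. So $f(u,\omega)=f(v,\omega)$. This proves Theorem 1. ∎

## 3. The variants stated by Lyons and Schramm

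**Bernoulli percolation** [LS, Theorem 1.1]. The event that some infinite cluster has type $1$ is invariant. For an ergodic percolation, such as Bernoulli percolation on an infinite transitive graph, it has probability $0$ or $1$. The common type is then deterministic.

**Scenery** [LS, Remark 3.4]. Here $\omega$ comes with jointly invariant marks, the type may depend on the marks, and insertion leaves the marks unchanged. In the definition of $f_r$, condition also on the marks in the ball. Then $f_r$ is equivariant almost surely, which suffices because mass transport is applied to expectations. Nothing else changes.

**Site and mixed percolation.** Opening a site, or an edge together with its endpoints, adds finitely many edges to the open subgraph. By Lemma 2(c), the set $W$ in Lemma 3 is still finite. The rest of the proof is the same.

**Quasi-transitive unimodular groups.** Use mass transport in the form (3) below, where the weights now take only finitely many values. Then (1) holds with $d$ replaced by a constant and $\varepsilon_r$ by its maximum over the orbits.

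## 4. Heavy clusters without unimodularity

Now let $\Gamma$ be any closed subgroup of $\mathrm{Aut}(G)$ with finitely many vertex orbits. Let $R$ contain one vertex from each orbit. The *weight* $m(x)$ is the left Haar measure of the stabilizer of $x$. A cluster $C$ is *heavy* if $\sum_{x\in C}m(x)=\infty$.

**Theorem 5.** *If $\omega$ is $\Gamma$-invariant and insertion tolerant, then almost surely all heavy clusters of $\omega$ have the same type.*

We use the general mass-transport principle ([BLPS, Corollary 3.7]; see also [Ta, Proposition 3.2]). The ratios $m(x)/m(y)$ are $\Gamma$-invariant, and every diagonally invariant $\varphi\ge0$ satisfies
$$\sum_{o\in R}\sum_{y\in V}\varphi(o,y)=\sum_{o\in R}\sum_{x\in V}\varphi(x,o)\,\frac{m(x)}{m(o)}.\tag{3}$$

We will run the tour inside a random slab of comparable weights. Such slabs are a standard device; see [T1, Hu]. Step 1 below is a form of Maharam's recurrence theorem [M], which we prove directly.

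*Proof.* Fix a vertex $v$ and an edge $e$, and put $\omega'=\omega\cup e$. It suffices to show that the event
$$Z=\{C_\omega(v)\text{ is heavy and }f(v,\omega)\ne f(v,\omega')\}$$
is null. Heavy clusters stay heavy under insertions, so Section 2.3 then applies with "heavy" in place of "infinite".

Let $L>0$, let $\theta$ be uniform on $[0,L)$ and independent of $\omega$, and put
$$j(x)=\big\lfloor(\log m(x)+\theta)/L\big\rfloor.$$
The *slabs* are the level sets of $j$. Each element of $\Gamma$ shifts $\log m$ by a constant. Hence the joint law of $\omega$ and the differences $j(x)-j(y)$ is invariant.

Let $\Lambda$ be the event that $v$ and both endpoints of $e$ lie in one slab. It depends only on $\theta$. Choose $L$ so large that $\mathbb P[\Lambda]>0$.

Weights within a slab differ by a factor of at most $e^L$. So (3) has the following consequence.

(∗) *For an invariant transport that moves mass only within slabs, the expected mass sent from $R$ and the expected mass received by $R$ are within a factor $e^L$ of each other.*

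**Step 1. Almost surely, a heavy cluster that meets a slab meets it in an infinite set.**

Let $K(y)$ be the intersection of $C_\omega(y)$ with the slab of $y$. For $k\ge1$, let $N_k(y)$ be the number of $x\in C_\omega(y)$ with $j(x)=j(y)+k$. Whenever $K(y)$ is finite, let each such $x$ send mass $1/|K(y)|$ to $y$.

For fixed $k$, each vertex sends at most $1$. Also $m(x)/m(y)\ge e^{(k-1)L}$ whenever $x$ sends mass to $y$. By (3), for $o\in R$,
$$\mathbb E\big[N_k(o)/|K(o)|\,;\ K(o)\text{ finite}\big]\le|R|\,e^{-(k-1)L}.$$
Sum over $k$ and use invariance. Almost surely, whenever $K(y)$ is finite, $C_\omega(y)$ has only finitely many vertices $x$ with $j(x)\ge j(y)$. So $m$ attains its maximum over this cluster on a finite nonempty set.

In each cluster whose weight is maximized on a finite nonempty set $Q$, let every vertex spread unit mass evenly over $Q$. By (3), for $o\in R$,
$$\mathbb E\Big[\frac1{|Q|}\sum_{x\in C_\omega(o)}\frac{m(x)}{m(o)}\,;\ o\in Q\Big]\le|R|.$$
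So almost surely no such cluster is heavy. This proves Step 1.

**Step 2. A forest in each slab.**

Define a graph $\eta(\omega)$ on $V$ as follows. Join two distinct vertices of the same slab $S$ if they are the ends of a path in $\omega$ with no interior vertex in $S$. The components of $\eta(\omega)$ are exactly the nonempty intersections of clusters with slabs.

Give each pair of vertices a cost $U$, equal to their distance in $G$ plus an independent uniform $[0,1]$ variable. Each vertex lies in only finitely many pairs of cost below any given bound. So every nonempty set of pairs leaving a finite set has a cheapest element. Lemma 2 therefore holds, with the same proof, for arbitrary graphs on $V$. Put
$$F=F(\eta(\omega)),\qquad F'=F(\eta(\omega')).$$

The part of $F$ in a slab $S$ depends only on the part of $\eta(\omega)$ in $S$, since a witness $K$ can be replaced by $K\cap S$. If both endpoints of $e$ lie in $S$, then $\eta(\omega)$ and $\eta(\omega')$ differ within $S$ at most by $e$. By Lemma 2(c), $F$ and $F'$ then differ within $S$ in at most two edges.

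**Step 3. The degrees in $F$ are integrable.**

Let $h$ be an edge of $F$. Consider the components of its two endpoints in the graph formed by the edges of $\eta(\omega)$ cheaper than $h$. A witness for $h$ separates them, so they are distinct and at least one is finite.

Let $J$ be the smaller component; in case of a tie, do the following for both. Each vertex of $J$ *pays for* $h$ by sending mass $1/|J|$ to each endpoint of $h$. Every vertex then receives at least its degree in $F$.

Suppose $x$ pays for $h$ as a member of $J$, and for a more expensive edge $h'$ as a member of $J'$. Then $J'$ contains both components associated with $h$, so $|J'|\ge2|J|$. Hence $x$ sends at most $2(1+\frac12+\frac14+\cdots)=4$ in total. By (∗),
$$\sum_{o\in R}\mathbb E[\deg_F o]\le4|R|e^L.$$
In particular, $F$ is almost surely locally finite. By absolute continuity, so is $F'$. Tours are therefore defined in both forests.

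**Step 4. The argument of Proposition 4.**

For any ordered pair $b$ of distinct vertices, define $M_{r,n}$ and $D_b$ as before, using the new forests and with $(U,\theta)$ in place of $U$. Tours stay in one cluster and one slab. By (∗), the transport that gave (1) now gives
$$\sup_n\,\mathbb P\big[(\omega,U,\theta)\in M_{r,n}\big]\le e^L\sum_{o\in R}\mathbb E\big[\deg_F o\,;\ o\text{ is $r$-bad in }\omega\big].$$
The right side tends to $0$ as $r\to\infty$, by Step 3 and martingale convergence. Absolute continuity and Fatou's lemma give $\mathbb P[D_b]=0$, exactly as before.

On $Z\cap\Lambda$, let $S$ be the slab of $v$. By Step 1, $C_\omega(v)\cap S$ is almost surely an infinite component of $\eta(\omega)$. By Steps 2 and 3, the proof of Lemma 3 applies within $S$, so some $D_b$ occurs. Thus $\mathbb P[Z\cap\Lambda]=0$. Since $Z$ and $\Lambda$ are independent and $\mathbb P[\Lambda]>0$, we conclude that $\mathbb P[Z]=0$. ∎
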